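\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ha}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\tM}{\widetilde M}
\newcommand{\tth}{\tilde\theta}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{\bf A Cartan--Hadamard Theorem for the Sharp Sobolev Inequality on CR Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let \(n\ge1\), \(Q=2n+2\), \(Q^*=2Q/(Q-2)\), and let \(K(n)\) be the best Folland--Stein constant of the Heisenberg group \(\Ha^n\). We prove that
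\[
\|u\|_{L^{Q^*}(M)}\le K(n)\|\nabla_bu\|_{L^2(M)}
\]
on every complete simply connected Sasakian manifold \(M^{2n+1}\) of nonpositive Tanaka--Webster sectional curvature, and that only \(\Ha^n\) admits an extremal. This is the CR form of Aubin's Cartan--Hadamard conjecture for the \(L^2\) Sobolev inequality. We obtain the inequality from a sharp Michael--Simon inequality for CR submanifolds of any codimension in such manifolds, which is also sharp under a negative curvature bound. For compact CR manifolds immersed in a sphere, it gives an explicit lower-order constant in the sharp Sobolev inequality of Tang and Zhang.
\end{abstract}

{\noindent\small{\bf Key words:} Sharp Sobolev inequality, Cartan--Hadamard conjecture, Michael--Simon inequality, Sasakian manifolds, CR submanifolds.}

{\noindent\small{\bf Mathematics Subject Classification (2020)}\quad 32V20 \(\cdot\) 53C25 \(\cdot\) 35H20 \(\cdot\) 46E35}

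\section{Introduction}

The best constant \(S_N\) in the Sobolev inequality on \(\R^N\), \(N\ge3\), was computed by Aubin \cite{A} and Talenti \cite{T}. Two problems of Aubin concern the inequality
\[
\|u\|_{L^{2N/(N-2)}}^2\le S_N^2\|\nabla u\|_{L^2}^2+A\|u\|_{L^2}^2
\]
on a Riemannian manifold. The first asks whether it holds for some \(A\) when the manifold is compact. Hebey and Vaugon \cite{HV} showed that it does, and the study of the least \(A\) became the second half of the \(AB\) program \cite{DH}. The second problem asks whether one can take \(A=0\) when the manifold is complete, simply connected and nonpositively curved. Its isoperimetric form is the Cartan--Hadamard conjecture. Weil, Kleiner and Croke proved that conjecture in dimensions two, three and four \cite{W,K,C}. In 2026 it was proved up to dimension nine by Chen, Ghomi and Wang \cite{CGW}, and in all dimensions in the OpenAI preprint \cite{OAI}; see also \cite{ADNR}. The main step in \cite{OAI} is a sharp \(L^2\) version, for hypersurfaces, of the Michael--Simon inequality \cite{MS,HS}. Case and Mengesha \cite{CM} proved the sharp \(L^2\) Michael--Simon inequality for Euclidean submanifolds of any codimension.

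In CR geometry the flat model is the Heisenberg group. There the Folland--Stein inequality \cite{FS} reads
\begin{equation}\label{FS}
\|u\|_{L^{Q^*}(\Ha^n)}^2\le K(n)^2\|\nabla_bu\|_{L^2(\Ha^n)}^2,\qquad Q=2n+2,\quad Q^*=2+\frac2n .
\end{equation}
Jerison and Lee \cite{JL88} found the best constant \(K(n)\) and the extremals. Frank and Lieb \cite{FL} gave another proof, based on the second variation at a minimizer. Improving an almost sharp inequality of Shi, Tang and Zhang \cite{TZ} recently solved the CR version of Aubin's first problem: on each compact strictly pseudoconvex manifold \((M,\theta)\) there is a constant \(A\) with
\begin{equation}\label{TZ}
\|u\|_{L^{Q^*}(M)}^2\le K(n)^2\|\nabla_bu\|_{L^2(M)}^2+A\|u\|_{L^2(M)}^2 .
\end{equation}
Their proof is by contradiction and gives no bound for \(A\).

We are not aware of earlier work on the CR version of the second problem. The Riemannian results do not apply to it. A Sasakian metric is positively curved on the planes containing the Reeb field. Moreover, the extremals of \eqref{FS} are not radial and their level sets are not the isoperimetric sets (for which see \cite{CKL}), so the usual passage from an isoperimetric inequality to a sharp Sobolev inequality is unavailable. The Michael--Simon inequalities of Montefalcone \cite{M} concern real hypersurfaces of Carnot groups and do not address sharp constants.

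Let \(g\) be the Levi metric and \(R\) the Tanaka--Webster curvature. For \(\kappa\le0\), consider the condition
\begin{equation}\label{curv}
R(V,W,W,V)\le\kappa\big(|V\wedge W|^2+3g(JV,W)^2\big)\qquad\text{for all horizontal }V,W .
\end{equation}
The right-hand side is the curvature of the complex space form of holomorphic sectional curvature \(4\kappa\). For \(\kappa=0\) the condition says that the horizontal sectional curvatures are nonpositive. We call a complete simply connected Sasakian manifold satisfying \eqref{curv} a \emph{Sasakian Cartan--Hadamard manifold with bound \(\kappa\)}.

\begin{thm}\label{thmCH}
Let \((M^{2n+1},\theta)\), \(n\ge1\), be a Sasakian Cartan--Hadamard manifold with bound \(\kappa\le0\).
\begin{itemize}
\item[\textup{(1)}] For all \(u\in C_c^\infty(M)\),
\[
\|u\|_{L^{Q^*}(M)}^2\le K(n)^2\int_M\big(|\nabla_bu|^2+n^2\kappa u^2\big)\,dv_\theta .
\]
\item[\textup{(2)}] Let \(\kappa=0\), and let \(D^{1,2}(M)\) be the completion of \(C_c^\infty(M)\) in the norm \(\|\nabla_bu\|_{L^2}\). Equality is attained by a nonzero \(u\in D^{1,2}(M)\) if and only if \((M,\theta)\) is isomorphic to the Heisenberg group.
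\end{itemize}
\end{thm}

No lower curvature bound is assumed. Part (1) is the codimension zero case of the next theorem. A \emph{pseudohermitian immersion} \(\iota:(M,\theta)\to(\tM,\tth)\) is a CR map with \(\iota^*\tth=\theta\). We write \(H\) for its horizontal mean curvature vector, defined in Section~\ref{secpre}. When \(\tM=\Ha^m=\C^m\times\R\) and \(\iota=(z,t)\), it is \(H=\Delta_bz\).

\begin{thm}\label{thmMS}
Let \((M^{2n+1},\theta)\), \(n\ge1\), be a strictly pseudoconvex pseudohermitian manifold. Suppose that it admits a pseudohermitian immersion into a Sasakian Cartan--Hadamard manifold \(\tM^{2m+1}\), \(m\ge n\), with bound \(\kappa\le0\). Then for all \(u\in C_c^\infty(M)\),
\begin{equation}\label{MS}
\|u\|_{L^{Q^*}(M)}^2\le K(n)^2\int_M\Big(|\nabla_bu|^2+\Big(\frac{|H|^2}4+n^2\kappa\Big)u^2\Big)dv_\theta .
\end{equation}
\end{thm}

Here \(M\) may be incomplete and may have torsion. All three constants in \eqref{MS} are optimal. Concentrating functions show that \(K(n)\) cannot be lowered on any \(M\). The constants give equality on the unit sphere \(S^{2n+1}\times\{0\}\subset\Ha^{n+1}\), so \(1/4\) cannot be lowered. Finally, \(n^2|\kappa|\) is the bottom of the spectrum of \(-\Delta_b\) on the Sasakian manifold \(\C H^n\times\R\) for which \eqref{curv} is an equality.

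Two special cases deserve mention. If \(N'\) is any complex submanifold of a K\"ahler Cartan--Hadamard manifold, then \(M=N'\times\R\) has \(H=0\), so it satisfies \eqref{FS}. If \(M\) is closed, then \(u=1\) and H\"older's inequality give the sharp Willmore-type bound \(\int_M|H|^Q\,dv_\theta\ge(2/K(n))^Q\).

Theorem~\ref{thmMS} also makes \eqref{TZ} explicit. We give the unit sphere of \(\C^m\) the contact form \(\theta_S=\frac12\sum(x_j\,dy_j-y_j\,dx_j)\).

\begin{corollary}\label{corA}
Let \(M^{2n+1}\) be closed, let \(z:M\to S^{2m-1}\subset\C^m\) be a CR immersion, and let \(\theta=z^*\theta_S\).
\begin{itemize}
\item[\textup{(1)}] Inequality \eqref{TZ} holds with \(A=\frac14K(n)^2\max_M|\Delta_bz|^2\).
\item[\textup{(2)}] If \(M\subset S^{2m-1}\) is the circle bundle over a smooth projective variety \(\Sigma^n\subset\C P^{m-1}\), then \eqref{TZ} holds with \(A=n^2K(n)^2\), whatever the degree of \(\Sigma\).
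\item[\textup{(3)}] If in \textup{(2)} \(n\ge2\) and the second fundamental form of \(\Sigma\) vanishes at some point, then \(n^2K(n)^2\) is the least admissible \(A\). This applies to all Fermat hypersurfaces of degree at least three.
\end{itemize}
\end{corollary}

Every strictly pseudoconvex real hypersurface locally satisfies the hypothesis of Theorem~\ref{thmMS} for a suitable contact form. So the theorem also implies \eqref{TZ} for all locally embeddable \(M\), in particular whenever \(n\ge2\); see Section~\ref{seccompact}.

The variational scheme of the proof comes from earlier work. We take a minimizer on a bounded domain, test its second variation with the coordinates of a balanced map, and reach a contradiction with the Dirichlet condition. Balancing is due to Hersch \cite{H} and Li--Yau \cite{LY}. Its use for \eqref{FS} is due to Frank--Lieb \cite{FL}, and the Dirichlet argument is that of \cite[Section~3]{OAI}.

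The new ingredient is the source of the test maps. We realize \(\tM\) at infinity of a complete K\"ahler manifold \(X\) which is at least as negatively curved as complex hyperbolic space, and we push \(M\) into \(X\) by CR maps. The functions \((\cosh r)^{-n}\), with \(r\) the distance from a point of \(X\), then replace the Jerison--Lee bubbles. The geodesic directions at that point replace the Cayley transform. Balancing becomes the choice of a barycenter in \(X\), as in \cite{BCG}.

Section~\ref{secpre} fixes notation and states the properties of \(X\). Section~\ref{secvar} treats minimizers, and Section~\ref{secpoint} contains the pointwise estimate. Theorems~\ref{thmMS} and~\ref{thmCH} are proved in Sections~\ref{secMS} and~\ref{secCH}. Compact manifolds are treated in Section~\ref{seccompact}, and \(X\) is constructed in Appendix~\ref{app}.

\section{Preliminaries}\label{secpre}

All structures are smooth, and manifolds have no boundary. Let \((M^{2n+1},\theta)\) be strictly pseudoconvex, with horizontal bundle \(G=\ker\theta\), complex structure \(J\) and Reeb field \(T\). The Levi metric is \(g=d\theta(\cdot,J\cdot)\) on \(G\), extended by \(g(T,\cdot)=0\). The volume form is \(dv_\theta=\theta\wedge(d\theta)^n\). We denote by \(\nabla_b\) the horizontal gradient and put \(\Delta_b=\operatorname{div}\nabla_b\). This is the horizontal trace of the Tanaka--Webster Hessian. The manifold is Sasakian if the flow of \(T\) preserves \(J\), and complete if the metric \(g+\theta^2\) is complete. From now on
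\[
q=Q^*=2+\frac2n,\qquad K=K(n),\qquad \|\cdot\|_p=\|\cdot\|_{L^p(M)},
\]
and integrals over \(M\) are taken against \(dv_\theta\).

On \(\Ha^n=\C^n\times\R\) we use \(\Theta=dt+\frac12\sum(x_j\,dy_j-y_j\,dx_j)\). This differs from the form in \cite{TZ} by a linear change of coordinates, so \(K(n)\) is the same.

The conformal sub-Laplacian is \(L_\theta=-\Delta_b+\frac n{2n+2}R_\theta\), where \(R_\theta\) is the Webster scalar curvature. If \(\hat\theta=w^{2/n}\theta\), then
\begin{equation}\label{conf}
L_\theta(w\psi)=w^{1+2/n}L_{\hat\theta}\psi ;
\end{equation}
see \cite{JL87}. On a Sasakian manifold, the horizontal curvature is that of the local K\"ahler quotients by the Reeb flow, and \(R_\theta\) is half their scalar curvature. On \((S^{2n+1},\theta_S)\) the Levi metric is the Euclidean one and \(L_{\theta_S}=-\Delta_b+n^2\).

On a K\"ahler manifold we write \(d^cf=-df\circ J\), so that
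\begin{equation}\label{ddc}
dd^cf(V,JV)=\Hess f(V,V)+\Hess f(JV,JV).
\end{equation}
A potential of a K\"ahler form \(\omega\) is a function \(\psi\) with \(\omega=\frac14dd^c\psi\). A map \(F\) from \(M\) to a complex manifold is CR if \(dF\circ J=J\circ dF\) on \(G\).

\begin{lemma}\label{lemchain}
Let \(F\) be a CR map from \(M\) to a K\"ahler manifold \(X\), and let \(\{e_k,Je_k\}_{k=1}^n\) be an orthonormal frame of \(G\). For \(f\in C^\infty(X)\),
\[
\Delta_b(f\circ F)=\sum_{k=1}^ndd^cf\big(dF(e_k),J\,dF(e_k)\big)+n\ip{\nabla f}{J\,dF(T)} .
\]
\end{lemma}

\begin{proof}
Put \(\varphi=f\circ F\). Let \(\beta\) be the one-form equal to \(-d\varphi\circ J\) on \(G\) and to zero on \(T\). For \(e\in G\), the horizontal part of \([e,Je]\) is \(\nabla_eJe-\nabla_{Je}e\). Since \(\nabla J=0\), we get
\[
d\beta(e,Je)=\nabla^2\varphi(e,e)+\nabla^2\varphi(Je,Je).
\]
Since \(F\) is CR, \(F^*d^cf=\beta-\ip{\nabla f}{J\,dF(T)}\,\theta\). Apply \(d\), evaluate on \((e_k,Je_k)\) and sum over \(k\).
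\end{proof}

The following description of the ambient manifolds is standard; compare \cite{He}.

\begin{lemma}\label{lemprod}
A Sasakian Cartan--Hadamard manifold \((\tM,\tth)\) with bound \(\kappa\le0\) is isomorphic to \((N\times\R,\ dt+\frac14d^c\psi)\). Here \(N\) is a complete simply connected K\"ahler manifold whose curvature satisfies \eqref{curv}, and \(\psi\) is a global potential of \(N\).
\end{lemma}

\begin{proof}
The Reeb field is a complete unit Killing field. Let \(\phi_t\) be its flow, fix \(p\in\tM\), and put \(\Psi(v,t)=\phi_t(\exp_pv)\) for horizontal \(v\) at \(p\). Geodesics that start horizontally stay horizontal and project to geodesics of the local quotients. These quotients are nonpositively curved. By Rauch's theorem, the horizontal part of \((d\exp_p)_v(w)\) has length at least \(|w|\).

Hence \(\Psi\) is a local diffeomorphism. It pulls the metric back to \(g_N+(dt+\alpha)^2\), where \(g_N\) and \(\alpha\) are independent of \(t\) and \(g_N\) dominates the Euclidean metric of the horizontal space at \(p\). This metric is complete, so \(\Psi\) is a covering, and therefore a diffeomorphism.

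The complex structure descends, and we obtain a complete K\"ahler manifold \(N\), diffeomorphic to \(\R^{2m}\), with K\"ahler form \(d\alpha\). The squared distance from a point is a strictly plurisubharmonic exhaustion, so \(N\) is Stein. Thus \(d\alpha=\frac14dd^c\psi\) for some \(\psi\). The form \(\alpha-\frac14d^c\psi\) is exact, and we absorb it into \(dt\).
\end{proof}

Let \(\iota:M\to\tM\) be a pseudohermitian immersion, and let \(\pi:\tM\to N\) be the projection. The horizontal mean curvature vector \(H\) is the trace over \(G\) of \(\nabla d(\pi\circ\iota)\). By the chain rule,
\[
\Delta_b(f\circ\pi\circ\iota)=\operatorname{tr}_G(\pi\circ\iota)^*\Hess f+df(H),\qquad f\in C^\infty(N).
\]
Comparing with Lemma~\ref{lemchain} and \eqref{ddc}, we find \(H=nJ\,d(\pi\circ\iota)(T)\). Let \(\widetilde T\) be the Reeb field of \(\tM\). As \(\iota^*\tth=\theta\), this means that
\begin{equation}\label{xi}
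d\iota(T)=\widetilde T+\xi,\qquad \xi\text{ horizontal},\qquad |H|=n|\xi| .
\end{equation}

The hypotheses and conclusion of Theorem~\ref{thmMS} are compatible with multiplying both contact forms by a positive constant. We may therefore assume that \(\kappa\in\{0,-1\}\). The next proposition is proved in Appendix~\ref{app}.

\begin{proposition}\label{propX}
Let \(\tM^{2m+1}\) be a Sasakian Cartan--Hadamard manifold with bound \(\kappa\in\{0,-1\}\) and Levi metric \(\tilde g\). There is a complete simply connected K\"ahler manifold \(X\) of complex dimension \(m+1\) with
\begin{equation}\label{curvX}
R_X(V,W,W,V)\le-|V\wedge W|^2-3\ip{JV}{W}^2\qquad\text{for all }V,W,
\end{equation}
and there are CR maps \(j_\Lambda:\tM\to X\), \(\Lambda>1\), such that
\begin{equation}\label{slices}
j_\Lambda^*\omega_X=\Lambda\,d\tth,\qquad j_\Lambda^*g_X=\Lambda\tilde g+4\Lambda(\Lambda+\kappa)\tth^2 .
\end{equation}
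If \(\kappa=0\), then \(X=\tM\times\R\), \(g_X=d\rho^2+e^{2\rho}\tilde g+4e^{4\rho}\tth^2\), and \(j_\Lambda(y)=(y,\frac12\log\Lambda)\).
\end{proposition}

In the rest of the paper we write
\[
h=\frac{|H|^2}4+n^2\kappa,\qquad \E(u,v)=\int_M\big(\ip{\nabla_bu}{\nabla_bv}+huv\big),\qquad \E(u)=\E(u,u).
\]

\section{Some variational estimates}\label{secvar}

For an open set \(\Omega\Subset M\), let \(S_0^{1,2}(\Omega)\) be the closure of \(C_c^\infty(\Omega)\) in the Folland--Stein space \(S^{1,2}(M)\). It embeds continuously in \(L^q\) and compactly in \(L^2\); see \cite{FS,JL87}. Set
\[
\lambda(\Omega)=\inf\{\E(u):u\in S_0^{1,2}(\Omega),\ \|u\|_q=1\}.
\]
We shall use the following localization formulas. If \(\sum\chi_i^2=1\) on the support of \(u\), then
\begin{equation}\label{IMS}
\|u\|_q^2\le\sum_i\|\chi_iu\|_q^2,\qquad \sum_i|\nabla_b(\chi_iu)|^2=|\nabla_bu|^2+u^2\sum_i|\nabla_b\chi_i|^2 .
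\end{equation}

\begin{proposition}\label{propmin}
If \(0\le\lambda(\Omega)<K^{-2}\), then \(\lambda(\Omega)\) is attained by a nonnegative function.
\end{proposition}

\begin{proof}
By Darboux's theorem, near any point there are coordinates in which \(\theta=\Theta\). After a linear symplectic change, the Levi metric is the standard one at that point. Using \eqref{FS} in small such charts together with \eqref{IMS}, we get for each \(\varepsilon>0\)
\begin{equation}\label{almost}
\|v\|_q^2\le(K^2+\varepsilon)\|\nabla_bv\|_2^2+C_\varepsilon\|v\|_2^2,\qquad v\in S_0^{1,2}(\Omega).
\end{equation}

Put \(\lambda=\lambda(\Omega)\) and take a minimizing sequence \(u_k\ge0\). It is bounded in \(S_0^{1,2}(\Omega)\). We may assume that \(u_k\to u\) weakly, in \(L^2\) and almost everywhere, and that \(\|u_k-u\|_q\to b\). The Brezis--Lieb lemma \cite{BL} gives \(\|u\|_q^q+b^q=1\), and hence \(\|u\|_q^2+b^2\ge1\). By weak convergence and \eqref{almost},
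\[
\lambda=\E(u)+\lim_k\|\nabla_b(u_k-u)\|_2^2\ge\lambda\|u\|_q^2+K^{-2}b^2\ge\lambda+(K^{-2}-\lambda)b^2 .
\]
So \(b=0\), and \(u\) is a minimizer.
\end{proof}

In the next lemma, \(\mathcal S\) is either \(S_0^{1,2}(\Omega)\) or, in the setting of Theorem~\ref{thmCH}(2), the space \(D^{1,2}(M)\).

\begin{lemma}\label{lemsecond}
Suppose that \(u\ge0\), \(\|u\|_q=1\), minimizes \(\E(v)/\|v\|_q^2\) on \(\mathcal S\setminus\{0\}\), with value \(\lambda\). Then \(\E(u,v)=\lambda\int u^{q-1}v\) for all \(v\in\mathcal S\), and
\[
\mathcal Q(v):=\E(v)-(q-1)\lambda\int_Mu^{q-2}v^2\ge0\qquad\text{whenever }\int_Mu^{q-1}v=0 .
\]
If \(\psi\) is bounded and smooth, and multiplication by \(\psi\) preserves \(\mathcal S\), then
\begin{equation}\label{Qform}
\mathcal Q(u\psi)=\int_Mu^2|\nabla_b\psi|^2-\frac{2\lambda}n\int_Mu^q\psi^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since \(q>2\), the nonnegative function \(s\mapsto\E(u+sv)-\lambda\|u+sv\|_q^2\) is \(C^2\) near its zero \(s=0\). Its first two derivatives there give the first two assertions. For \eqref{Qform}, use
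\[
|\nabla_b(u\psi)|^2=\ip{\nabla_bu}{\nabla_b(u\psi^2)}+u^2|\nabla_b\psi|^2
\]
and the first assertion with \(v=u\psi^2\).
\end{proof}

\section{A pointwise estimate}\label{secpoint}

Let \(X\) be as in Proposition~\ref{propX}. For \(o,x\in X\) and \(r=d(o,x)\), define
\[
f_o(x)=\log\cosh r,\qquad Z_o(x)=\frac{\tanh r}{r}\exp_o^{-1}(x)\in T_oX .
\]
Both are smooth in \((o,x)\), and \(|\nabla f_o|=|Z_o|=\tanh r\). If \(X\) is complex hyperbolic space, then \(Z_o\) is the ball model centered at \(o\), and \(2f_o\) is its usual potential.

\begin{lemma}\label{lemcomp}
For every \(V\in T_xX\),
\[
dd^cf_o(V,JV)\ge2|V|^2,\qquad |dZ_o(V)|\le(\sech r)\,|V| .
\]
\end{lemma}

\begin{proof}
By continuity we may assume that \(x\ne o\). Let \(\gamma:[0,r]\to X\) be the unit speed geodesic from \(o\) to \(x\). Let \(Y\) be the Jacobi field with \(Y(0)=0\) and \(Y(r)=V^\perp\), the component of \(V\) normal to \(\gamma'\). The field \(J\gamma'\) is parallel. Write \(Y=bJ\gamma'+Y_1\) with \(Y_1\perp J\gamma'\). By the second variation formula and \eqref{curvX},
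\begin{align*}
\Hess r(V,V)&\ge\int_0^r(b'^2+4b^2)\,ds+\int_0^r(|Y_1'|^2+|Y_1|^2)\,ds\\
&\ge2\coth(2r)\,b(r)^2+\coth r\,|Y_1(r)|^2\\
&=\coth r\,|V^\perp|^2+\tanh r\,dr(JV)^2 .
\end{align*}
Since \(\Hess f_o=\sech^2r\,dr^2+\tanh r\,\Hess r\), it follows that
\[
\Hess f_o(V,V)\ge|V|^2-df_o(V)^2+df_o(JV)^2 .
\]
Adding the same inequality for \(JV\) proves the first estimate.

The bound on \(\Hess r\) also gives \((|Y|^2)'\ge2\coth s\,|Y|^2\). Thus
\begin{equation}\label{rauch}
s\mapsto|Y(s)|/\sinh s\ \text{ is nondecreasing, with limit }|Y'(0)|\text{ at }s=0 .
\end{equation}
Differentiating \(Z_o=\tanh r\;\gamma'(0)\), we get the orthogonal decomposition
\begin{equation}\label{dZ}
dZ_o(V)=\sech^2r\;dr(V)\,\gamma'(0)+\tanh r\;Y'(0).
\end{equation}
By \eqref{rauch}, \(\tanh r\,|Y'(0)|\le\sech r\,|V^\perp|\). The second estimate follows.
\end{proof}

\begin{lemma}\label{lembary}
For every Borel probability measure \(\mu\) on \(X\), there is \(o\in X\) with \(\int_XZ_o\,d\mu=0\).
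\end{lemma}

\begin{proof}
Fix \(o_0\) and put \(B(o)=\int_X(f_o-f_{o_0})\,d\mu\). The integrand is bounded in absolute value by \(d(o,o_0)\), and its gradient in \(o\) is \(-Z_o\). So \(B\) is \(C^1\), with gradient \(-\int Z_o\,d\mu\). Choose a ball centered at \(o_0\) of measure at least \(2/3\). On it the integrand is at least \(d(o,o_0)-C\). Hence \(B(o)\ge\frac13d(o,o_0)-C\), and \(B\) has a minimum point.
\end{proof}

We now return to the immersion \(\iota:M\to\tM\). Given \(\Lambda>1\) and \(o\in X\), define on \(M\)
\begin{equation}\label{data}
F=j_\Lambda\circ\iota,\qquad r=d(o,F),\qquad \varphi=f_o\circ F,\qquad Z=Z_o\circ F,\qquad P=\Lambda\sech^2r .
\end{equation}
We write \(Z_1,\dots,Z_{2m+2}\) for the real components of \(Z\) in a unitary frame at \(o\), and \(|\nabla_bZ|^2=\sum|\nabla_bZ_j|^2\).

\begin{proposition}\label{proppoint}
We have \(|Z|^2=1-P/\Lambda\), and \(|dZ(V)|^2\le P|V|^2\) for all \(V\in G\). In particular \(|\nabla_bZ|^2\le2nP\). Moreover, \(U=e^{-n\varphi}\) satisfies
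\[
-\Delta_bU+hU\ge n^2PU\qquad\text{on }M .
\]
\end{proposition}

\begin{proof}
The map \(F\) is CR. By \eqref{xi} and \eqref{slices},
\begin{equation}\label{dF}
|dF(V)|^2=\Lambda|V|^2\quad(V\in G),\qquad |dF(T)|^2=4\Lambda(\Lambda+\kappa)+\frac{\Lambda}{n^2}|H|^2 .
\end{equation}
The assertions about \(Z\) follow from Lemma~\ref{lemcomp}.

Since \(F^*\omega_X=\Lambda\,d\theta\), the vector \(J\,dF(T)\) is orthogonal to \(dF(G)\). Split \(\nabla f_o=a^\top+a^\perp\), with \(a^\top\in dF(G)\) and \(a^\perp\) orthogonal to \(dF(G)\). Then
\[
|\nabla_b\varphi|^2=\Lambda|a^\top|^2=\Lambda-P-\Lambda|a^\perp|^2 .
\]
Lemmas~\ref{lemchain} and~\ref{lemcomp} give
\[
\Delta_b\varphi\ge2n\Lambda+n\ip{a^\perp}{J\,dF(T)} .
\]
Therefore
\begin{align*}
-\frac{\Delta_bU}U=n\Delta_b\varphi-n^2|\nabla_b\varphi|^2
&\ge n^2\big(\Lambda+P+\Lambda|a^\perp|^2+\ip{a^\perp}{J\,dF(T)}\big)\\
&\ge n^2\Big(\Lambda+P-\frac{|dF(T)|^2}{4\Lambda}\Big).
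\end{align*}
By \eqref{dF}, the last expression equals \(n^2P-h\).
\end{proof}

\begin{corollary}\label{corhardy}
For every \(\Lambda>1\), \(o\in X\) and \(v\in C_c^\infty(M)\),
\begin{equation}\label{hardy}
\E(v)\ge n^2\int_MPv^2+\int_M|\nabla_bv+nv\nabla_b\varphi|^2 .
\end{equation}
\end{corollary}

\begin{proof}
Integrating by parts, \(\int|\nabla_bv|^2=\int|\nabla_bv-v\nabla_b\log U|^2-\int v^2\Delta_bU/U\). Now apply Proposition~\ref{proppoint}.
\end{proof}

\section{The proof of Theorem~\ref{thmMS}}\label{secMS}

We may assume that \(M\) is connected, because the first inequality in \eqref{IMS} allows us to sum over components. Let \(\Omega\Subset M\) be open and nonempty, with \(\overline\Omega\ne M\). We claim that
\begin{equation}\label{claim}
\lambda(\Omega)\ge K^{-2}.
\end{equation}

Suppose not, and put \(\lambda=\lambda(\Omega)\). Inequality \eqref{hardy} extends to \(S_0^{1,2}(\Omega)\) by density, so \(\lambda\ge0\). Proposition~\ref{propmin} gives a minimizer \(u\ge0\) with \(\|u\|_q=1\), which we extend by zero to \(M\).

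For each \(\Lambda>1\), apply Lemma~\ref{lembary} to the image of \(u^q\,dv_\theta\) under \(j_\Lambda\circ\iota\). This gives a point \(o=o_\Lambda\) for which the functions \eqref{data} satisfy
\[
\int_Mu^qZ_j=0,\qquad 1\le j\le2m+2 .
\]
By Lemma~\ref{lemsecond}, \(\mathcal Q(uZ_j)\ge0\). We sum \eqref{Qform} over \(j\), and then use Proposition~\ref{proppoint} and \eqref{hardy}:
\begin{equation}\label{chain}
\lambda\int_Mu^q|Z|^2\le\frac n2\int_Mu^2|\nabla_bZ|^2\le n^2\int_MPu^2\le\lambda-\int_M|\nabla_bu+nu\nabla_b\varphi|^2 .
\end{equation}

The last inequality shows that \(\int u^2\sech^2r\le\lambda/(n^2\Lambda)\). Along a sequence \(\Lambda\to\infty\) we therefore have \(\sech r\to0\) almost everywhere on \(\{u>0\}\). By dominated convergence,
\begin{equation}\label{Zone}
\int_Mu^q|Z|^2\to1 .
\end{equation}
Comparing the two ends of \eqref{chain}, we obtain
\begin{equation}\label{square}
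\nabla_bu+nu\nabla_b\varphi\to0\qquad\text{in }L^2(M).
\end{equation}

For any \(\eta\in C_c^\infty(M)\), \eqref{hardy} gives
\[
n\|\eta\nabla_b\varphi\|_2\le\|\nabla_b\eta\|_2+\E(\eta)^{1/2},
\]
and the right-hand side depends on neither \(\Lambda\) nor \(o_\Lambda\). So a subsequence of \(-n\nabla_b\varphi\) converges weakly in \(L^2_{\rm loc}(M)\) to a horizontal field \(\Gamma\). By \eqref{square}, \(\nabla_bu=u\Gamma\) almost everywhere on \(M\). For \(\delta>0\) this gives
\[
\nabla_b\frac u{u+\delta}=\frac{\delta u}{(u+\delta)^2}\,\Gamma .
\]
The right-hand side is bounded by \(|\Gamma|\) and tends to zero pointwise as \(\delta\to0\). Hence every horizontal vector field annihilates the indicator function of \(\{u>0\}\) in the sense of distributions. The same is then true of their commutators, and so of all vector fields. The indicator function is therefore constant almost everywhere. It vanishes on the nonempty open set \(M\setminus\overline\Omega\), so \(u=0\). This contradicts \(\|u\|_q=1\), and \eqref{claim} is proved.

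If \(M\) is noncompact, \eqref{claim} gives \eqref{MS} at once. If \(M\) is compact, it gives \eqref{MS} for all functions vanishing near a fixed point. Such functions are dense in \(S^{1,2}(M)\), because a cutoff at scale \(\delta\) has energy \(O(\delta^{Q-2})\). Theorem~\ref{thmMS} follows. \qed

\section{The proof of Theorem~\ref{thmCH}}\label{secCH}

Part (1) is Theorem~\ref{thmMS} for the identity map, which has \(H=0\). In part (2), the Heisenberg group has extremals by \cite{JL88}, so only the converse needs proof.

Let \(\kappa=0\) and \(\tM=M\), so that \(h=0\) and \(m=n\). Suppose that \(u\in D^{1,2}(M)\) satisfies \(\|u\|_q=1\) and \(\E(u)=\lambda:=K^{-2}\). Replacing \(u\) by \(|u|\), we may assume that \(u\ge0\). Then
\begin{equation}\label{EL}
-\Delta_bu=\lambda u^{q-1},
\end{equation}
and \(u\) is smooth and positive by the local regularity theory and Harnack inequality of \cite[Section~5]{JL87}.

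By Fatou's lemma, \eqref{hardy} holds on \(D^{1,2}(M)\). Since \(|Z|\le1\) and \(|\nabla_bZ|^2\le2nP\), multiplication by \(Z_j\) is bounded on \(D^{1,2}(M)\), uniformly in \(\Lambda\) and \(o\). Choose \(o_\Lambda\) as in Section~\ref{secMS}. Then \eqref{chain} and \eqref{Zone} remain valid. Thus, along a sequence \(\Lambda\to\infty\),
\begin{equation}\label{sat}
\mathcal Q(uZ_j)\to0\quad\text{for each }j,\qquad \int_Mu^2\big(2nP-|\nabla_bZ|^2\big)\to0 .
\end{equation}
We regard \(Z\) as a map into \(\C^{n+1}\) by means of the unitary frame at \(o_\Lambda\). We shall pass to subsequences without changing notation.

\medskip
\noindent\emph{Step 1. The maps \(Z\) converge to a smooth horizontally conformal map.}
The functions \(uZ_j\) are bounded in \(D^{1,2}(M)\). We may assume that they converge weakly and almost everywhere to functions \(u\zeta_j\). By dominated convergence and \eqref{Zone},
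\[
|\zeta|=1,\qquad \int_Mu^q\zeta_j=0,\qquad \int_Mu^qZ_j^2\to\int_Mu^q\zeta_j^2 .
\]
Lemma~\ref{lemsecond}, weak lower semicontinuity and \eqref{sat} give \(0\le\mathcal Q(u\zeta_j)\le0\). Hence \(\E(uZ_j)\to\E(u\zeta_j)\), and the convergence is strong.

The function \(v=u\zeta_j\) minimizes \(\mathcal Q\) on the hyperplane \(\int u^{q-1}v=0\). So
\[
-\Delta_bv-(q-1)\lambda u^{q-2}v=cu^{q-1}
\]
for a constant \(c\). Testing with \(u\) shows that \(c=0\). By hypoellipticity \(\zeta\) is smooth, and by \eqref{EL},
\[
-\operatorname{div}(u^2\nabla_b\zeta)=\frac{2\lambda}nu^q\zeta .
\]
Take the inner product with \(\zeta\) and use \(|\zeta|=1\). This gives
\[
|\nabla_b\zeta|^2=2nP_\infty,\qquad\text{where }P_\infty=n^{-2}\lambda u^{2/n}>0 .
\]

By the strong convergence and \eqref{sat}, we may assume that at almost every point
\begin{equation}\label{good}
Z\to\zeta,\qquad \nabla_bZ\to\nabla_b\zeta,\qquad P\to P_\infty .
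\end{equation}
At such a point \(|d\zeta(V)|^2\le P_\infty|V|^2\) on \(G\), and the traces of the two sides agree. Therefore, everywhere on \(M\),
\begin{equation}\label{conformal}
|d\zeta(V)|^2=P_\infty|V|^2,\qquad V\in G .
\end{equation}

\medskip
\noindent\emph{Step 2. The points \(o_\Lambda\) stay in a compact subset of \(X\).}
Let \(y\) be a point where \eqref{good} holds. Let \(\gamma:[0,r]\to X\) be the unit speed geodesic from \(o_\Lambda\) to \(j_\Lambda(y)\). Since \(\Lambda\sech^2r\) has a positive limit, \(r\le\frac12\log\Lambda+C\) with \(C\) independent of \(\Lambda\). The coordinate \(\rho\) of Proposition~\ref{propX} is \(1\)-Lipschitz and equals \(\frac12\log\Lambda\) at \(\gamma(r)\). Hence
\[
\rho(\gamma(s))\ge\max\{s-C,\ \rho(o_\Lambda)-s\}.
\]
In particular \(\rho\ge-C\) along \(\gamma\), including at \(o_\Lambda\).

On \(\{\rho\ge-C\}\) we have \(g_X\ge c\,e^{2\rho}(g+\theta^2)\) for some \(c>0\). So the projection of \(\gamma\) to \(M\) has length at most
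\[
c^{-1/2}\int_\R e^{-\max\{s-C,\,\rho(o_\Lambda)-s\}}\,ds=C'e^{-\rho(o_\Lambda)/2}.
\]
Applying this to two distinct points \(y\), we see that \(\rho(o_\Lambda)\) is bounded above. The same estimate keeps the projection of \(o_\Lambda\) in a bounded subset of \(M\). This proves the assertion. We may now assume that \(o_\Lambda\to o\) and that the chosen frames converge.

\medskip
\noindent\emph{Step 3. The map \(\zeta\) sends \(G\) into the horizontal bundle of \(S^{2n+1}\).}
Let \(y\) and \(\gamma\) be as in Step 2, and let \(V\in G_y\) be a unit vector. Let \(Y\) be the Jacobi field along \(\gamma\) with \(Y(0)=0\) and \(Y(r)=(dj_\Lambda V)^\perp\).

As \(\Lambda\to\infty\) we have \(r\to\infty\). The first term in \eqref{dZ} has length at most \(P/\sqrt\Lambda\), which tends to zero. Thus
\[
\gamma'(0)\to\zeta(y),\qquad Y'(0)\to a:=d\zeta(V),
\]
and \(|a|^2=P_\infty(y)\) by \eqref{conformal}. On the other hand,
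\[
\frac{|Y(r)|}{\sinh r}\le\frac{\sqrt\Lambda}{\sinh r}\to|a| .
\]
Let \(Y_\infty\) be the Jacobi field along \(s\mapsto\exp_o(s\zeta(y))\) with \(Y_\infty(0)=0\) and \(Y_\infty'(0)=a\). By \eqref{rauch} and continuous dependence on initial data, \(|Y_\infty(s)|=|a|\sinh s\) for all \(s\ge0\). Compare this with the expansion
\[
|Y_\infty(s)|^2=|a|^2s^2-\tfrac13R_X(a,\zeta,\zeta,a)s^4+O(s^5).
\]
We get \(R_X(a,\zeta,\zeta,a)=-|a|^2\). Since \(a\perp\zeta\), \eqref{curvX} forces \(\ip a{J\zeta}=0\). This holds for almost every \(y\), and hence for every \(y\).

\medskip
\noindent\emph{Step 4. Conclusion.}
By Step 3, \(\zeta^*\theta_S=k\theta\) for some function \(k\). By \eqref{conformal}, \(d\zeta\) maps \(G\) isomorphically onto the horizontal bundle of the sphere. Let \(J'\) be the pullback to \(G\) of the complex structure of the sphere. The identity \(\zeta^*d\theta_S=k\,d\theta\) on \(G\) then reads \(P_\infty J'=kJ\). So \(k=\pm P_\infty\) and \(J'=\pm J\), with the same sign.

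After composing with complex conjugation if necessary, \(\zeta\) is a local CR diffeomorphism with \(\zeta^*\theta_S=P_\infty\theta\). The function \(P_\infty^{n/2}\) is a constant multiple of \(u\). Hence \eqref{conf} gives
\[
L_\theta u=n^2P_\infty u=\lambda u^{q-1}.
\]
Together with \eqref{EL}, this shows that \(R_\theta=0\). The K\"ahler manifold \(N\) of Lemma~\ref{lemprod} thus has nonpositive sectional curvature and zero scalar curvature. So \(N=\C^n\), and \(M\) is the Heisenberg group. \qed

\section{The lower-order constant on compact manifolds}\label{seccompact}

\begin{proof}[Proof of Corollary~\ref{corA}]
The map \((z,0):M\to\Ha^m\) is a pseudohermitian immersion with \(H=\Delta_bz\). So (1) follows from Theorem~\ref{thmMS}. In (2), the Reeb field generates the circle action and \(Tz=2iz\). Hence \(H=niTz=-2nz\) and \(|H|^2/4=n^2\).

For (3), let \(p\in M\) lie over a point where the second fundamental form of \(\Sigma\) vanishes. By the Gauss equation, \(\frac n{2n+2}R_\theta(p)=n^2\). For \(n\ge2\), Jerison and Lee \cite{JL89} construct test functions \(u_\varepsilon\), concentrating at \(p\) at scale \(\varepsilon\), with
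\[
\|u_\varepsilon\|_q=1,\qquad \int_Mu_\varepsilon L_\theta u_\varepsilon\le K^{-2}+O(\varepsilon^4).
\]
They are truncated standard bubbles in normal coordinates, up to a fixed positive factor. Thus \(\varepsilon^{-2}u_\varepsilon^2\,dv_\theta\) tends to a positive multiple of \(\delta_p\). Inserting \(u_\varepsilon\) in \eqref{TZ} gives
\[
\int_M\Big(AK^{-2}-\frac n{2n+2}R_\theta\Big)u_\varepsilon^2\ge-O(\varepsilon^4),
\]
and therefore \(A\ge n^2K^2\).

Finally, let \(\Sigma=\{\sum z_j^d=0\}\) with \(d\ge3\), and let \(\omega^d=-1\). Near \([1:\omega:0:\dots:0]\) the hypersurface is a graph \(z_1=\omega+O(|z'|^d)\), where \(z_0=1\) and \(z'\) denotes the remaining coordinates. So its second fundamental form vanishes at that point.
\end{proof}

\begin{proposition}\label{proplocal}
Every point of a strictly pseudoconvex hypersurface in \(\C^{n+1}\) has a neighborhood which, with a suitable contact form, admits a pseudohermitian immersion into a Sasakian Cartan--Hadamard manifold of dimension \(2n+3\).
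\end{proposition}

\begin{proof}
In suitable holomorphic coordinates the hypersurface is \(\operatorname{Im}w=|z|^2+(\text{terms of weight}\ge3)\), where \(z\) has weight one and \(w\) has weight two. Its parabolic dilates converge smoothly on compact sets to \(\operatorname{Im}w=|z|^2\). Applying a Cayley transform, we see that a neighborhood of the point is CR equivalent to an open piece of \(\{\psi=0\}\), where
\[
\psi=-\log(1-|x|^2)-1+\eta
\]
on the unit ball \(B\subset\C^{n+1}\). Here \(\eta\) is supported in a fixed compact set and is as small as we wish in \(C^4\). For small \(\eta\), the function \(\psi\) is the potential of a complete negatively curved K\"ahler metric on \(B\). Then \(x\mapsto(x,0)\) is a pseudohermitian immersion of \((\{\psi=0\},\frac14d^c\psi)\) into \((B\times\R,\ dt+\frac14d^c\psi)\).
\end{proof}

Let \((M,\theta)\) be compact and locally embeddable; for \(n\ge2\) embeddability is automatic \cite{BM}. By Proposition~\ref{proplocal}, Theorem~\ref{thmMS} and \eqref{conf}, each point has a neighborhood such that \eqref{TZ} holds for functions supported in it. Then \eqref{IMS} gives \eqref{TZ} on \(M\). This argument does not reach the three-dimensional structures that are not locally embeddable, which \cite{TZ} also covers.

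\appendix
\section{The curvature of the K\"ahler filling}\label{app}

We prove Proposition~\ref{propX}. The metric is an instance of the Calabi ansatz \cite{Ca}. Write \(\tM=N\times\R\) and \(\tth=dt+\frac14d^c\psi\) as in Lemma~\ref{lemprod}. We define a domain \(X\subset N\times\C\) and functions \(\Phi\) and \(\Lambda\) on it as follows.

If \(\kappa=0\), put \(s=\operatorname{Im}w-\psi(z)\) and
\[
X=\{s>0\},\qquad \Phi=-\log s,\qquad \Lambda=\frac1s,\qquad t=\tfrac14\operatorname{Re}w .
\]
If \(\kappa=-1\), put \(\sigma=|w|^2e^{\psi(z)}\) and
\[
X=\{\sigma<1\},\qquad \Phi=\psi-\log(1-\sigma),\qquad \Lambda=\frac1{1-\sigma},\qquad t=\tfrac12\arg w .
\]
In both cases \(X\) is diffeomorphic to \(N\times\R^2\), and we set \(\omega_X=\frac14dd^c\Phi\). Let \(\pi:X\to N\) be the projection. The maps \(j_\Lambda\) are
\[
j_\Lambda(z,t)=\big(z,\ 4t+i(\psi(z)+\Lambda^{-1})\big),\qquad
j_\Lambda(z,t)=\big(z,\ (1-\Lambda^{-1})^{1/2}e^{-\psi(z)/2+2it}\big),
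\]
respectively. They cover the level sets of the function \(\Lambda\).

\begin{lemma}\label{lemcurv}
The form \(\omega_X\) is K\"ahler. Denote by \(R^c\) the curvature tensor of constant holomorphic sectional curvature \(4c\) built from the metric under consideration. Then
\[
R_X=R_X^{-1}+\Lambda\,\pi^*\big(R_N-R_N^\kappa\big).
\]
In particular, \eqref{curvX} holds.
\end{lemma}

\begin{proof}
Put \(\psi_0=|z|^2\) and \(\psi_{-1}=-\log(1-|z|^2)\). Let \(\Phi_\kappa\) be the function \(\Phi\) built from \(\psi_\kappa\), namely
\[
\Phi_0=-\log(\operatorname{Im}w-|z|^2),\qquad \Phi_{-1}=-\log(1-|z|^2-|w|^2).
\]
Both are potentials of complex hyperbolic space with holomorphic sectional curvature \(-4\).

Fix \((z_0,w_0)\in X\). In K\"ahler normal coordinates centered at \(z_0\),
\[
\psi=2\operatorname{Re}k+\psi_\kappa+p(z,\bar z)+O(|z|^5),
\]
where \(k\) is holomorphic and \(p\) is a real polynomial of bidegree \((2,2)\). Replace \(w\) by \(w-2ik\) if \(\kappa=0\), and by \(we^k\) if \(\kappa=-1\). This removes \(k\) from \(\Phi\), up to a pluriharmonic function, so we may assume that \(k=0\). In both cases \(\partial\Phi/\partial\psi=\Lambda\) at fixed \(w\). Hence
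\[
\Phi=\Phi_\kappa+\Lambda(z_0,w_0)\,p(z,\bar z)+O\big((|z|+|w-w_0|)^5\big).
\]
In particular \(\omega_X\) agrees with the model form at \((z_0,w_0)\), so it is positive.

Up to a universal factor, the curvature of a K\"ahler metric with potential \(\Phi\) is
\[
-\Phi_{i\bar jk\bar l}+\Phi^{a\bar b}\Phi_{ik\bar b}\Phi_{a\bar j\bar l}.
\]
The potentials \(\Phi\) and \(\Phi_\kappa\) agree to third order at the point. So \(R_X-R_X^{-1}\) is given there by \(-\Lambda p_{i\bar jk\bar l}\), and has only \(z\)-components. The same computation on \(N\) shows that \(R_N-R_N^\kappa\) is given at \(z_0\) by \(-p_{i\bar jk\bar l}\). This proves the formula. Inequality \eqref{curvX} now follows from \eqref{curv} on \(N\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propX}]
Regard \(\tth=dt+\frac14d^c\psi\) as a form on \(X\), away from \(\{w=0\}\) when \(\kappa=-1\). It equals \(-\frac14d^cs\) in the first case and \(\frac14d^c\log\sigma\) in the second. Direct differentiation gives, in both cases,
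\[
\omega_X=d(\Lambda\tth),\qquad d^c\Lambda=4\Lambda(\Lambda+\kappa)\tth,\qquad d\tth=\pi^*\omega_N .
\]
The second identity shows that \(\ker\tth\) is the complex tangent bundle of each level set of \(\Lambda\). Since \(\pi\) is holomorphic, each \(j_\Lambda\) is CR. The three identities together give
\[
g_X=\frac{d\Lambda^2}{4\Lambda(\Lambda+\kappa)}+\Lambda\,\pi^*g_N+4\Lambda(\Lambda+\kappa)\tth^2,
\]
and \eqref{slices} follows. Put \(\Lambda=e^{2\rho}\) if \(\kappa=0\), and \(\Lambda=\cosh^2\rho\) with \(\rho\ge0\) if \(\kappa=-1\). The first term of \(g_X\) becomes \(d\rho^2\). This proves the last assertion of the proposition.

It remains to check completeness. Along a curve of finite length \(\rho\) is bounded, so \(\Lambda\) is bounded above and bounded away from zero. The projection of the curve to \(N\) then has finite length and stays in a compact set. For \(\kappa=-1\) this confines the curve to a compact subset of \(X\). For \(\kappa=0\), the last term of \(g_X\) also bounds \(t\) along the curve, with the same conclusion.
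\end{proof}

\end{document}
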